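# Hereditary Discrepancy Minimization and Factorization Norms in Almost Input-Sparsity Time

Claude

*Autonomous unpublished manuscript*

## Abstract

We give almost-linear time algorithms for discrepancy minimization and related problems on an arbitrary real $m\times n$ matrix $A$ with $N$ nonzero entries. They are based on a multi-level preconditioner in which every level is a column sample of the input, inverted with the help of a sparser sample at the next level.

The cost of this preconditioner is governed by an average condition number that weights each column by its sparsity. We show that the systems arising in the following problems can be arranged to keep this quantity small.

1. We find a coloring $\chi\in\{\pm1\}^n$ with $\|A\chi\|_\infty=O(\sqrt{\log m\log n})\cdot\mathrm{herdisc}(A)$ in $N^{1+o(1)}$ time. This improves both the $\tilde O(N+n^{2.53})$ running time and the approximation ratio of [Deng, Song, Weinstein].
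2. We approximate the factorization norm $\gamma_2(A)$ within $1+\epsilon$ in $N^{1+o(1)}\mathrm{poly}(1/\epsilon)$ time. This gives an $O(\log^{3/2}m)$-approximation of hereditary discrepancy in almost-linear time.
3. We approximate the nuclear norm in the same time, removing the additive $n^2$ term from the bound of [Dereziński, Sidford].

All results hold in the real RAM model, and none uses fast matrix multiplication.

## 1 Introduction

The discrepancy of $A\in\mathbb R^{m\times n}$ is $\mathrm{disc}(A)=\min_{\chi\in\{\pm1\}^n}\|A\chi\|_\infty$. Colorings of small discrepancy are used to round linear programs, to build geometric samples and to design experiments. Approximating $\mathrm{disc}(A)$ is NP-hard in a strong sense [CNN11]. The standard benchmark for general matrices is therefore the hereditary discrepancy $\mathrm{herdisc}(A)$, the largest discrepancy of a column submatrix.

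Bansal [Ban10] showed that a coloring within a logarithmic factor of $\mathrm{herdisc}(A)$ can be found in polynomial time, using a random walk guided by semidefinite programs. Much faster algorithms are known when the target is a worst-case bound, as for bounded entries [JSS23] or bounded column norms [ALS21]. Those targets can exceed $\mathrm{herdisc}(A)$ by a polynomial factor. This leaves the following question.

**Problem 1.1.** *Can a coloring with discrepancy at most $\mathrm{polylog}(mn)\cdot\mathrm{herdisc}(A)$ be found in time almost linear in the number of nonzero entries of $A$?*

Larsen [Lar23] replaced the semidefinite programs by eigenvector computations and obtained $\tilde O(mn^2+n^3)$ time. Deng, Song and Weinstein [DSW22] reduced this to $\tilde O(\mathrm{nnz}(A)+n^{2.53})$, which answers the question for very tall matrices. Both algorithms explicitly construct and maintain a subspace of dimension $\Omega(n)$. Faster matrix multiplication [Ope26] can lower the exponent of such methods, but not below 2.

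### 1.1 Main Results

We answer Problem 1.1 affirmatively for matrices of every shape and sparsity. Throughout, $N=\mathrm{nnz}(A)$.

**Theorem 1.1** (Main result, informal Theorem 3.4). *There is an algorithm that, with high probability, finds $\chi\in\{\pm1\}^n$ with*
$$\|A\chi\|_\infty=O\big(\sqrt{\log m\log n}\big)\cdot\mathrm{herdisc}(A)$$
*in time $N\cdot2^{O(\sqrt{\log N})}$.*

| Method | Ratio to $\mathrm{herdisc}(A)$ | Time |
|---|---|---|
| Semidefinite programming [Ban10, JR22] | $O(\sqrt{\log m\log n})$ | polynomial |
| Larsen [Lar23] | $O(\log n\log^{3/2}m)$ | $\tilde O(mn^2+n^3)$ |
| Deng, Song, Weinstein [DSW22] | $O(\log n\log^{3/2}m)$ | $\tilde O(N+n^{2.53})$ |
| **Theorem 1.1** | $O(\sqrt{\log m\log n})$ | $N^{1+o(1)}$ |

The formal theorem is stronger in two ways. It rounds any fractional starting point, and it replaces $\mathrm{herdisc}(A)$ by the determinant lower bound. In that form it matches the bound of Jiang and Reis [JR22], which is tight for a wide range of $m$ [LN24].

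**Factorization norm.** The norm $\gamma_2(A)$ is the minimum, over factorizations $A=LR$, of the largest row norm of $L$ times the largest column norm of $R$. It appears in communication complexity and differential privacy, and it determines hereditary discrepancy up to logarithmic factors [MNT20]. The general algorithms we know for computing it either solve a semidefinite program or repeatedly form dense matrix square roots.

**Theorem 1.2** (Factorization norm, informal Theorem 3.7). *With high probability, $\gamma_2(A)$ can be approximated within $1+\epsilon$ in time $N^{1+o(1)}\mathrm{poly}(1/\epsilon)$. Hence $\mathrm{herdisc}(A)$ can be approximated within $O(\log^{3/2}m)$ in time $N^{1+o(1)}$.*

**Nuclear norm.** For square matrices and constant accuracy, the time to approximate the nuclear norm $\|A\|_*$ has been reduced from $\tilde O(n^{2.18})$ [MNS+18] to $\tilde O(n^{2.11})$ [DMY25], and then to $\tilde O(N+n^2)$ [DS25]. We obtain a bound that is almost linear for sparse matrices too.

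**Theorem 1.3** (Nuclear norm, informal Theorem 3.7). *With high probability, $\|A\|_*$ can be approximated within $1+\epsilon$ in time $N^{1+o(1)}\mathrm{poly}(1/\epsilon)$.*

### 1.2 Our Techniques

Our starting point is the Multi-level Sketched Preconditioning of Dereziński, Musco and Yang [DMY25]. They precondition a linear system with a regularized low-rank approximation. Instead of inverting it explicitly, they apply its inverse through further levels of sketching and preconditioning. The running time then depends on an average of the singular values. Dereziński and Sidford [DS25] extended this to a long chain of preconditioners with increasing regularization.

**A chain whose levels get sparser.** A sketch mixes columns, so it may have as many nonzeros as the input. We use column samples instead, and run each level only on the rows that it or a deeper level touches.

Suppose that $B$ has $n$ equally sparse columns and $\sigma_i(B)\le n/i$. With regularization $t^2$, a sample of about $n/t$ columns approximates $BB^\top$, so multiplying by this level costs about $\mathrm{nnz}(B)/t$. Nested Chebyshev iterations visit the level about $t$ times. The factors of $t$ cancel, and each level costs about one pass over the input.

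**Small hereditary discrepancy gives this singular value decay.** By the Cauchy–Binet formula, suitably normalized row reweightings of column submatrices of $A$ satisfy $\sigma_i\lesssim\mathrm{herdisc}(A)\cdot n/i$. We can therefore sample quickly from Gaussians whose covariance is the inverse of a regularized, reweighted Gram matrix. Logarithmically many reweightings give a Gaussian that has small variance along every row of $A$ and constant variance in an average coordinate. A random walk with $O(\log^2 n)$ such steps produces the coloring.

**Unequal column sparsities.** The cancellation above fails if the sampled columns are much denser than average. In the walk, we avoid this by moving only the sparser half of the available columns. For norm estimation, we regularize each column in proportion to its number of nonzeros. This changes the norm very little and makes dense columns unlikely to be sampled.

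### 1.3 Additional Related Work

Recursive Chebyshev preconditioning comes from Laplacian solvers [ST14]. Our chain is built by decreasing the regularization gradually, as in [KLM+14]. It uses ridge leverage score sampling [CMM17], with scores estimated by random projection [SS11]. Reducing spectral sums to regularized solves follows [MNS+18].

Gaussian walks for discrepancy originate in [Ban10, LM12], and slowing a walk near the boundary of the cube appears in [ABG+20]. Cauchy–Binet arguments like ours are used in [MNT20, JR22]. Our row weights come from a regularized form of the John ellipsoid iteration of [CCLY19].

For $\gamma_2$ we use its description as a maximum of weighted nuclear norms [LSS08]. Our update is a two-sided relative of the fixed-point iteration of [DMR+22], and we analyze it with the matrix geometric mean [And79].

## 2 Preliminaries

**Notation.** We write $\|A\|$, $\|A\|_F$, $\|A\|_*$ and $\|A\|_{\max}$ for the operator, Frobenius, nuclear and largest-entry norms. The singular values are $\sigma_1\ge\sigma_2\ge\cdots$, padded with zeros. The submatrix with columns in $F$ is $A_F$, and $D_u=\mathrm{diag}(u)$. We write $X\approx_cY$ if $c^{-1}Y\preceq X\preceq cY$, and use the same notation for scalars.

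We assume that $A$ has no zero row or column and that $N\ge2$, so $m,n\le N$. "With high probability" means with probability $1-N^{-c}$ for any desired constant $c$.

The determinant lower bound $\mathrm{detLB}(A)$ is the maximum of $|\det A'|^{1/i}$ over all $i$ and all $i\times i$ submatrices $A'$. By Hadamard's inequality, $\|A\|_{\max}\le\mathrm{detLB}(A)\le\sqrt n\|A\|_{\max}$.

**Lemma 2.1** ([LSV86]; [MNT20]). *We have $\mathrm{detLB}(A)\le2\,\mathrm{herdisc}(A)$. Also, for an absolute constant $C$,*
$$\frac{\gamma_2(A)}{C\log 2m}\le\mathrm{herdisc}(A)\le C\sqrt{\log 2m}\;\gamma_2(A).$$

**Sampling and preconditioning.** For a matrix $B$ with columns $b_j$ and for $t>0$, define the ridge leverage scores
$$p_j(t)=b_j^\top(BB^\top+t^2I)^{-1}b_j .$$
We use three standard facts.

**Lemma 2.2** (Column sampling; [Tro12], see also [CMM17]). *Let $B$ have $m$ rows, and let $\min\{1,C\log(2m/\delta)\,p_j(t)\}\le\pi_j\le1$ for a sufficiently large constant $C$. Form $S$ by including each column $b_j/\sqrt{\pi_j}$ independently with probability $\pi_j$. Then $SS^\top+t^2I\approx_2BB^\top+t^2I$ with probability $1-\delta$.*

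**Lemma 2.3** (Preconditioned Chebyshev iteration; see [ST14]). *Let $H,Z$ be positive definite with $\alpha H^{-1}\preceq Z\preceq\kappa\alpha H^{-1}$ for known $\alpha,\kappa$, and let $\xi\in(0,1]$. There is a symmetric linear operator $Z'\approx_{1+\xi}H^{-1}$ that can be applied using $O(\sqrt\kappa\log(2/\xi))$ multiplications by $H$ and $Z$ and as many vector operations.*

**Lemma 2.4** (Johnson–Lindenstrauss). *Fix vectors $y_1,\dots,y_n$ and $\eta\in(0,1]$. Let $G$ have $r=C\eta^{-2}\log(2n/\delta)$ rows, with independent $\mathcal N(0,1/r)$ entries. With probability $1-\delta$, we have $\|Gy_j\|^2\approx_{1+\eta}\|y_j\|^2$ for all $j$.*

**Computational Model.** We count exact arithmetic operations, comparisons and square roots, and allow unit-cost Gaussian and Bernoulli samples. Matrices are given as lists of nonzero entries. We do not analyze finite precision.

## 3 Main Technical Results

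We first state our linear system solver and then derive the results of Section 1 from it. For a matrix $B$, let $c_j=\mathrm{nnz}(b_j)$ and define
$$\Psi(B)=\sup_{t\ge1}\ t\sum_jc_j\,p_j(t).$$

**Theorem 3.1** (Main technical result). *Let $B$ have no zero row or column, let $K\ge\max\{2,\mathrm{nnz}(B),\|B\|_F\}$, and fix a constant $c\ge1$. With probability at least $1-K^{-c}$, Algorithm 2 builds a symmetric linear operator*
$$Y\approx_{1+K^{-c}}(I+B^\top B)^{-1},$$
*and both the construction and each application of $Y$ take time*
$$\big(\mathrm{nnz}(B)+\Psi(B)\big)\cdot2^{O(\sqrt{\log K})}.$$

The proof is in Section 4. The algorithm does not need to know $\Psi(B)$. The next lemma explains why $\Psi$ acts as an average condition number.

**Lemma 3.2.** *For any partition $J_1,\dots,J_r$ of the columns,*
$$\Psi(B)\le\frac12\sum_{h=1}^r\Big(\max_{j\in J_h}c_j\Big)\|B_{J_h}\|_* .$$

*Proof.* For any column set $J$ we have $BB^\top\succeq B_JB_J^\top$. Therefore
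$$\sum_{j\in J}p_j(t)\le\sum_i\frac{\sigma_i(B_J)^2}{\sigma_i(B_J)^2+t^2}\le\frac{\|B_J\|_*}{2t}.$$
Multiply by $t\max_{j\in J}c_j$ and sum over the parts. ∎

### 3.1 Application to Discrepancy Minimization

Write $\Delta=\mathrm{detLB}(A)$, and let $a_i^\top$ be the rows of $A$. The following lemma, proved in Section 5, supplies the steps of our walk.

**Lemma 3.3** (Gaussian step). *Given a nonempty $F\subseteq[n]$ and $\tau\ge8\Delta$, we can with high probability construct a sampler for a centered Gaussian vector, supported on $F$, whose covariance $\Sigma$ satisfies*
$$\Sigma\preceq2I,\qquad\mathrm{tr}\,\Sigma\ge|F|/10,\qquad a_i^\top\Sigma a_i\le3\tau^2\quad\text{for all }i.$$
*Constructing the sampler and drawing a sample take $\mathrm{nnz}(A_F)\cdot2^{O(\sqrt{\log N})}$ time.*

**Theorem 3.4** (Formal version of Theorem 1.1). *Given $A$ and $y\in[-1,1]^n$, in time $N\cdot2^{O(\sqrt{\log N})}$ we can with high probability compute $\chi\in\{\pm1\}^n$ such that*
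$$\|A(\chi-y)\|_\infty=O\big(\sqrt{\log(2m)\log(2n)}\big)\cdot\mathrm{detLB}(A).$$

Theorem 1.1 follows by taking $y=0$ and applying Lemma 2.1.

**Algorithm 1.** Rounding $y$, given a parameter $\tau$.

1. Set $\rho=2\sqrt{\ln(10^4n)}$, $\theta=1/(8\rho)$ and $T=\lceil80\theta^{-2}\ln(8n)\rceil$.
2. Obtain $x$ from $y$ by rounding each coordinate with $1-|y_j|\le1/n$ to a nearest sign.
3. Repeat $T$ times:
   - Form the classes $F_l=\{j:\ 2^{-l-1}<1-x_j^2\le2^{-l}\}$ for $l=0,1,\dots$
   - For each nonempty class, independently draw $g_l$ using Lemma 3.3.
   - Set $\tilde g_l=g_l$ if $\|g_l\|_\infty\le\rho$, and $\tilde g_l=0$ otherwise.
   - Update $x\leftarrow x+\theta\sum_l2^{-l}\tilde g_l$.
4. Round each coordinate of $x$ to a nearest sign and return the result.

*Proof of Theorem 3.4.* Suppose first that $8\Delta\le\tau\le16\Delta$. There are at most $nT$ calls to Lemma 3.3. For the analysis, replace any failed sampler by one that satisfies the lemma. With high probability this does not change the execution.

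**Part 1: The walk stays in the cube.** Fix $j\in F_l$, and write $d=1-x_j^2$. Its increment $h=\theta2^{-l}\tilde g_{l,j}$ satisfies $|h|\le2^{-l}/8\le d/4$. Since $1-|x_j|\ge d/2$, the coordinate stays in $(-1,1)$. Moreover,
$$d/3\le1-(x_j+s)^2\le3d/2\qquad\text{whenever }|s|\le|h|.\tag{3.1}$$

**Part 2: The walk approaches a vertex.** The vector $\tilde g_l$ has a symmetric distribution, so it has mean zero. Since $\Sigma\preceq2I$,
$$\Pr[\|g_l\|_\infty>\rho]\le2ne^{-\rho^2/4}=1/5000,\qquad\mathbb E\,g_{l,j}^4\le12.$$
By Cauchy–Schwarz, truncation lowers the second moment of each coordinate by at most $\sqrt{12/5000}<1/20$. Hence $\mathbb E\|\tilde g_l\|^2\ge|F_l|/20$.

Let $\varphi(z)=\sqrt{1-z^2}$ and $\Phi(x)=\sum_j\varphi(x_j)$. We have $\varphi''(z)=-(1-z^2)^{-3/2}$, so Taylor's theorem and (3.1) give
$$\varphi(x_j+h)\le\varphi(x_j)+\varphi'(x_j)h-\tfrac14d^{-3/2}h^2\le\varphi(x_j)+\varphi'(x_j)h-\tfrac14\theta^22^{-l/2}\tilde g_{l,j}^2 .$$
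Thus the contribution of $F_l$ to $\Phi$ drops in expectation by at least $\theta^22^{-l/2}|F_l|/80$. That contribution is at most $2^{-l/2}|F_l|$. Each step therefore multiplies $\mathbb E\Phi$ by at most $1-\theta^2/80$.

Initially $\Phi\le n$, so after $T$ steps $\mathbb E\Phi\le1/8$. With probability at least $7/8$ the walk ends with $\Phi\le1$. In that case line 4 moves $x$ by $\sum_j(1-|x_j|)\le\Phi\le1$ in $\ell_1$ norm. Line 2 also moves it by at most 1. Together these roundings change each entry of $Ax$ by at most $2\|A\|_{\max}\le2\Delta$.

**Part 3: The rows stay balanced.** Condition on the past and on the samplers of the current step. By symmetry, for all real $\lambda$,
$$\mathbb E\,e^{\lambda a_i^\top\tilde g_l}=\mathbb E\cosh(\lambda a_i^\top\tilde g_l)\le\mathbb E\cosh(\lambda a_i^\top g_l)\le e^{3\lambda^2\tau^2/2}.$$
The classes use independent samples, and $\sum_l4^{-l}\le4/3$. So each increment of $a_i^\top x$ is conditionally subgaussian with variance proxy $4\theta^2\tau^2$.

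The sum of the increments is subgaussian with variance proxy $V=4\theta^2\tau^2T=O(\Delta^2\log2n)$. By a union bound, with probability at least $7/8$ the walk changes every entry of $Ax$ by at most $\sqrt{2V\ln(16m)}$. Combined with Part 2, one run achieves the claimed bound with probability at least $1/2$.

**Part 4: Total cost.** By (3.1), every class index is $O(T+\log n)$, so the classes can be formed in $\tilde O(n)$ time. They are disjoint, so one step costs $N\cdot2^{O(\sqrt{\log N})}$. There are $T=O(\log^22n)$ steps.

Finally, $\Delta$ is unknown. We try $\tau=8\cdot2^i\|A\|_{\max}$ for $i=0,\dots,\lceil\log_2n\rceil$, and one of these values lies in $[8\Delta,16\Delta]$. For each value we make $O(\log N)$ independent runs, abandoning any run that exceeds the time bound above. We return the coloring that minimizes $\|A(\chi-y)\|_\infty$. ∎

### 3.2 Applications to Matrix Norm Estimation

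Both norm algorithms use the diagonal of a regularized matrix square root. The following lemma is proved in Section 6.

**Lemma 3.5** (Diagonal estimates). *Let $M$ have no zero row or column, with column sparsities $c_j$ summing to $N$. Given $\mu\ge\|M\|_*$ and $\epsilon\in(0,1/10]$, define*
$$\Lambda=\frac{\epsilon\mu}{N}\,\mathrm{diag}(c_j),\qquad Q=(M^\top M+\Lambda^2)^{1/2}.$$
*For any constant $c$, with probability $1-(N/\epsilon)^{-c}$ we can compute numbers $q_j\in[Q_{jj},(1+\epsilon)Q_{jj}]$ for all $j$ in time $N\epsilon^{-4}\,2^{O(\sqrt{\log(N/\epsilon)})}$.*

The trace of $Q$ is the nuclear norm of $M$ stacked on $\Lambda$, and $\mathrm{tr}\,\Lambda=\epsilon\mu$. Consequently,
$$\|M\|_*\le\sum_jq_j\le(1+\epsilon)(\|M\|_*+\epsilon\mu).\tag{3.2}$$

Call a positive definite matrix $X$ a *certificate* for a symmetric matrix $S$ if $-X\preceq S\preceq X$. The next lemma collects known properties of certificates. We include the short proof.

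**Lemma 3.6.** *(a) If $X$ is a certificate for $S$, then $\gamma_2(S)\le\max_jX_{jj}$.*

*(b) If $X_1,\dots,X_T$ are certificates for $S$ and $T$ is a power of two, then there is a certificate $X$ with $X_{jj}\le\prod_s(X_s)_{jj}^{1/T}$ for all $j$.*

*Proof.* (a) Write $S=X^{1/2}\cdot(EX^{1/2})$, where $E=X^{-1/2}SX^{-1/2}$ has norm at most 1. Row $j$ of the first factor and column $j$ of the second have squared norm at most $X_{jj}$.

(b) By induction it suffices to treat $T=2$. Write $X_1=VV^\top$ and $X_2=VDV^\top$ with $D$ diagonal, and let $S'=V^{-1}SV^{-\top}$. Then $\|S'\|\le1$ and $\|D^{-1/2}S'D^{-1/2}\|\le1$.

The square of the symmetric matrix $D^{-1/4}S'D^{-1/4}$ is similar to $S'\cdot D^{-1/2}S'D^{-1/2}$, so its eigenvalues are at most 1. Hence $X=VD^{1/2}V^\top$ is a certificate. Cauchy–Schwarz gives $X_{jj}^2\le(X_1)_{jj}(X_2)_{jj}$. ∎

**Theorem 3.7** (Formal version of Theorems 1.2 and 1.3). *Given $A$ and $\epsilon\in(0,1/10]$, we can with high probability approximate $\gamma_2(A)$ and $\|A\|_*$ within a factor $1+\epsilon$, in time*
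$$N\epsilon^{-5}\,2^{O(\sqrt{\log(N/\epsilon)})}.$$

*Proof.* Let $\nu$ denote the norm to be estimated. We show how to turn any upper bound $\mu\ge\nu$ into a number $\mu'$ with
$$\nu\le\mu'\le(1+3\epsilon)(\nu+\epsilon\mu).\tag{3.3}$$
Both norms lie between $\|A\|_{\max}$ and $N\|A\|_{\max}$. Starting from the latter value and applying (3.3) for $O(\log(N/\epsilon))$ rounds gives $\nu\le\mu\le(1+6\epsilon)\nu$. Rescaling $\epsilon$ then proves the theorem.

For the nuclear norm, (3.3) follows from (3.2) with $M=A$.

For the factorization norm, let $S=\left(\begin{smallmatrix}0&A\\A^\top&0\end{smallmatrix}\right)$, of order $n'=m+n$. Then $\gamma_2(S)=\gamma_2(A)$: the matrix $A$ is a submatrix of $S$, and a factorization of $A$ with balanced factors gives a block factorization of $S$. For any probability vector $w$ and any optimal factorization $S=LR$,
$$\|D_w^{1/2}SD_w^{1/2}\|_*\le\|D_w^{1/2}L\|_F\,\|RD_w^{1/2}\|_F\le\nu.\tag{3.4}$$

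Let $T$ be the least power of two with $T\ge\epsilon^{-1}\ln n'$, and let $w^0$ be uniform. For $s=0,\dots,T-1$, apply Lemma 3.5 to $M_s=D_{w^s}^{1/2}SD_{w^s}^{1/2}$, which is allowed by (3.4). Denote the resulting square root by $Q_s$ and the estimates by $q^s$. Set
$$E_s=\sum_jq^s_j,\qquad w^{s+1}=q^s/E_s .$$
All weights stay positive, so each $M_s$ has the sparsity pattern of $S$. We output $\mu'=e^\epsilon E$, where $E=\max_sE_s$.

The upper bound in (3.3) follows from (3.2), (3.4) and $e^\epsilon(1+\epsilon)\le1+3\epsilon$.

For the lower bound, operator monotonicity of the square root gives $Q_s\succeq(M_s^2)^{1/2}\succeq\pm M_s$. Thus $X_s=D_{w^s}^{-1/2}Q_sD_{w^s}^{-1/2}$ is a certificate for $S$, and $(X_s)_{jj}\le E\,w_j^{s+1}/w_j^s$. The product telescopes:
$$\prod_{s<T}(X_s)_{jj}\le E^T\,\frac{w_j^T}{w_j^0}\le E^Tn'.$$
By Lemma 3.6, $\nu\le E\,(n')^{1/T}\le\mu'$.

In total there are $O(\epsilon^{-1}\log^2(N/\epsilon))$ calls to Lemma 3.5, which gives the running time and the success probability. ∎

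The algorithm returns the value of $\gamma_2(A)$. It does not form a factorization, which may be dense even when $A$ is sparse. The approximation of hereditary discrepancy in Theorem 1.2 follows from Lemma 2.1.

## 4 Multi-level Preconditioning for Sparse Linear Systems

We now prove Theorem 3.1. Set
$$L=\big\lceil\sqrt{\log_2K}\big\rceil,\qquad\beta=2^L,\qquad t_\ell=\beta^\ell,\qquad G_\ell=BB^\top+t_\ell^2I\qquad(0\le\ell\le L).$$
Then $t_L\ge K\ge\|B\|$, and $G_\ell\preceq G_{\ell+1}\preceq\beta^2G_\ell$.

Level $\ell$ consists of a rescaled column sample $S_\ell$, the matrix $H_\ell=S_\ell S_\ell^\top+t_\ell^2I$, and an operator $Z_\ell$ approximating $H_\ell^{-1}$. Let $U_\ell$ be the set of rows in which at least one of $S_\ell,\dots,S_L$ has a nonzero entry.

**Algorithm 2.** Construction of $Y\approx(I+B^\top B)^{-1}$.

1. Let $S_L$ be empty and $Z_L=t_L^{-2}I$.
2. For $\ell=L-1,\dots,0$:
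   - Use $Z_{\ell+1}$ to compute estimates $\hat p_j\approx_{16}p_j(t_{\ell+1})$.
   - Set $\pi_j=\min\{1,\,C\beta^2\hat p_j\log K\}$ for a sufficiently large constant $C$.
   - Draw $S_\ell$ as in Lemma 2.2, redrawing until $\mathrm{nnz}(S_\ell)\le2\sum_jc_j\pi_j$.
   - On the coordinates $U_\ell$, define $Z_\ell$ by Lemma 2.3 with matrix $H_\ell$, preconditioner $Z_{\ell+1}$ and $\xi=1$. On the other coordinates, define $Z_\ell=t_\ell^{-2}I$.
3. Define $\tilde Z$ by Lemma 2.3 with matrix $G_0$, preconditioner $Z_0$ and $\xi=K^{-c-2}/4$.
4. Return the operator $Y=I-B^\top\tilde ZB$.

### 4.1 Proof of Theorem 3.1

We prove by downward induction that
$$H_\ell\approx_2G_\ell,\qquad Z_\ell\approx_2H_\ell^{-1}.\tag{4.1}$$
This holds for $\ell=L$ because $t_L\ge\|B\|$. Assume that it holds at level $\ell+1$. Each random step below fails with probability at most $K^{-c'}$ for a sufficiently large constant $c'$, and we take a union bound over these steps.

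**Part 1: Estimating the scores.** Write $H_{\ell+1}=PP^\top$ with $P=[S_{\ell+1},\ t_{\ell+1}I]$. By (4.1),
$$Z_{\ell+1}H_{\ell+1}Z_{\ell+1}\approx_4H_{\ell+1}^{-1}\approx_2G_{\ell+1}^{-1}.$$
Hence $\|P^\top Z_{\ell+1}b_j\|^2\approx_8p_j(t_{\ell+1})$.

Take a Gaussian matrix $G$ with $O(\log K)$ rows, compute $W=Z_{\ell+1}PG^\top$, and set $\hat p_j=\|W^\top b_j\|^2$. Lemma 2.4 gives $\hat p_j\approx_{16}p_j(t_{\ell+1})$ for all $j$. This costs $O(\log K)$ applications of $Z_{\ell+1}$ and $O(\mathrm{nnz}(B)\log K)$ further operations.

**Part 2: Sampling the next level.** We have $p_j(t_\ell)\le\beta^2p_j(t_{\ell+1})\le16\beta^2\hat p_j$, so the probabilities $\pi_j$ satisfy the hypothesis of Lemma 2.2.

By Markov's inequality, a draw is accepted with probability at least $1/2$. So $O(\log K)$ draws suffice, and conditioning on acceptance at most doubles the failure probability in Lemma 2.2. Thus $H_\ell\approx_2G_\ell$. By the definition of $\Psi$,
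$$\mathrm{nnz}(S_\ell)\le O(\beta^2\log K)\sum_jc_j\,p_j(t_{\ell+1})\le O(\beta\log K)\,\frac{\Psi(B)}{\beta^\ell}.\tag{4.2}$$

**Part 3: Inverting the next level.** We have $Z_{\ell+1}\approx_4G_{\ell+1}^{-1}$ and $H_\ell\approx_2G_\ell$. Therefore
$$\frac1{8\beta^2}H_\ell^{-1}\preceq Z_{\ell+1}\preceq8H_\ell^{-1}.$$
Both $H_\ell$ and $Z_{\ell+1}$ are block diagonal with respect to $U_\ell$ and its complement, so these inequalities also hold on the block $U_\ell$. There, Lemma 2.3 gives a 2-approximation of $H_\ell^{-1}$ in $O(\beta)$ iterations. On the complement, $H_\ell=t_\ell^2I$ is inverted exactly. This proves (4.1).

In particular $Z_0\approx_4G_0^{-1}$, so $\tilde Z\approx_{1+\xi}G_0^{-1}$ requires $O(\log K)$ iterations. The Woodbury identity states that $(I+B^\top B)^{-1}=I-B^\top G_0^{-1}B$. Since $\|B^\top G_0^{-1}B\|\le1$, we get
$$\|Y-(I+B^\top B)^{-1}\|\le\xi=K^{-c-2}/4 .$$
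The smallest eigenvalue of $(I+B^\top B)^{-1}$ is at least $1/(2K^2)$, which gives the claimed multiplicative approximation.

**Part 4: Total cost.** Let $s_\ell=\sum_{i\ge\ell}\mathrm{nnz}(S_i)$. Then $|U_\ell|\le s_\ell$, and summing (4.2) gives
$$s_\ell=O(\beta\log K)\,\Psi(B)/\beta^\ell.$$

Let $\mathcal T_\ell$ be the time to apply $Z_\ell$ on the coordinates $U_\ell$. If $U_\ell$ is empty, no call is made and $\mathcal T_\ell=0$. Otherwise, each Chebyshev iteration multiplies by $S_\ell$ and $S_\ell^\top$, applies $Z_{\ell+1}$ on $U_{\ell+1}$, and performs $O(|U_\ell|)$ further operations. For an absolute constant $C_1\ge2$, this gives
$$\mathcal T_\ell\le C_1\beta\,(s_\ell+\mathcal T_{\ell+1}).$$
Unrolling the recurrence, for every $\ell$,
$$\mathcal T_\ell\le\sum_{i=0}^{L-1}(C_1\beta)^{i+1}s_i=O\big(C_1^L\beta^2\log K\big)\,\Psi(B)=2^{O(\sqrt{\log K})}\,\Psi(B).$$

Applying $Z_\ell$ to a full vector takes $O(\mathrm{nnz}(B))$ additional time. The construction uses $O(L\log K)$ such applications and passes over $B$, and each application of $Y$ uses $O(\log K)$. ∎

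## 5 Gaussian Steps from the Determinant Lower Bound

To prove Lemma 3.3, we first bound the singular values of reweighted submatrices of $A$.

**Lemma 5.1.** *For every $u\in\mathbb R^m_{\ge0}$, every set $J$ of $k$ columns and every $i\ge1$,*
$$\sigma_i\big(D_u^{1/2}A_J\big)\le\frac{e\Delta\sqrt{k\|u\|_1}}{i}.$$

*Proof.* By Cauchy–Binet, the $i$th elementary symmetric polynomial of the squared singular values is the sum of the squared $i\times i$ minors. Hence
$$\sigma_i^{2i}\le\Delta^{2i}\binom ki\sum_{|R|=i}\ \prod_{r\in R}u_r\le\Delta^{2i}\cdot\frac{k^i}{i!}\cdot\frac{\|u\|_1^i}{i!}.$$
The claim follows from $i!\ge(i/e)^i$. ∎

### 5.1 Proof of Lemma 3.3

Let $J$ consist of the $k=\lceil|F|/2\rceil$ sparsest columns in $F$. At least $|F|/2$ columns of $F$ are at least as dense as every column of $J$. So each column of $J$ has at most $2\,\mathrm{nnz}(A_F)/|F|$ nonzeros.

Let $\bar A$ be $A_J/\tau$ with its zero rows deleted, and denote its rows by $\bar a_i^\top$. For positive row weights $u$, define
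$$B(u)=D_u^{1/2}\bar A,\qquad\Sigma(u)=\big(I+B(u)^\top B(u)\big)^{-1},\qquad\phi_i(u)=\bar a_i^\top\Sigma(u)\,\bar a_i .$$

**Part 1: Sampling for given weights.** Suppose that $\|u\|_1\le2k$, and write $B=B(u)$. Since $\tau\ge8\Delta$ and $e\sqrt2<4$, Lemma 5.1 gives
$$\sigma_i(B)\le\frac k{2i}.\tag{5.1}$$
Thus $\|B\|_F\le k\le N$ and $\|B\|_*=O(k\log2k)$. Lemma 3.2, with a single part, gives $\Psi(B)=O(\mathrm{nnz}(A_F)\log N)$.

Theorem 3.1 with $K=N$ now provides $Y\approx_{1.1}\Sigma(u)$ within the claimed time. For independent standard Gaussian vectors $z_1,z_2$, the vector
$$g=Y(z_1+B^\top z_2)$$
is a centered Gaussian with covariance $Y\Sigma(u)^{-1}Y\approx_{1.21}\Sigma(u)$.

Average $(\bar a_i^\top g)^2$ over $O(\log N)$ independent samples and multiply by $\sqrt2$. By Lemma 2.4, with high probability this yields estimates $\hat\phi_i(u)\in[\phi_i(u),2\phi_i(u)]$ for all $i$.

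**Part 2: Choosing the weights.** Let $T=\lceil\log_22m\rceil$. Starting from $u^0_i=1/m$, iterate
$$u_i^{s+1}=u_i^s\,\hat\phi_i(u^s),\qquad s=0,\dots,T-1 .$$
The numbers $u_i\phi_i(u)$ are the diagonal entries of $B(I+B^\top B)^{-1}B^\top$. Each is at most 1, and their sum is at most $k$. So every iterate satisfies $u_i^s\le2$ and $\|u^s\|_1\le2k$, and Part 1 applies throughout. Telescoping gives
$$\prod_{s<T}\phi_i(u^s)\le u_i^T/u_i^0\le2m .$$

Let $\bar u=\frac1T\sum_{s<T}u^s$. The function
$$\frac1{\phi_i(u)}=\min\big\{x^\top(I+\bar A^\top D_u\bar A)x\ :\ \bar a_i^\top x=1\big\}$$
is a minimum of affine functions of $u$, so it is concave. By concavity and the inequality of arithmetic and geometric means,
$$\phi_i(\bar u)\le\prod_{s<T}\phi_i(u^s)^{1/T}\le(2m)^{1/T}\le2 .$$

**Part 3: The final sampler.** We use the sampler of Part 1 with weights $\bar u$, extended by zeros outside $J$. Its covariance $\Sigma$ satisfies $\Sigma\preceq1.21\,I$. For every row of $A$ we have $a_i^\top\Sigma a_i\le2.42\,\tau^2$, and this variance is zero for rows that vanish on $J$.

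By (5.1), at least $k/2$ of the $k$ singular values of $B(\bar u)$ are at most 1. Therefore $\mathrm{tr}\,\Sigma(\bar u)\ge k/4\ge|F|/8$, and $\mathrm{tr}\,\Sigma\ge|F|/10$.

The construction invokes Part 1 only $T+1$ times, which gives the running time. ∎

## 6 Estimating the Diagonal of a Matrix Square Root

*Proof of Lemma 3.5.* Rescale so that $\mu=1$, and let $K=N/\epsilon$ and $H=M^\top M+\Lambda^2$. The eigenvalues of $Q=H^{1/2}$ lie in $[1/K,2]$. Let $\eta$ be a sufficiently small constant multiple of $\epsilon$.

**Part 1: Reduction to linear systems.** For $x>0$,
$$\sqrt x=\frac4\pi\int_0^\infty f_x(t)\,dt,\qquad f_x(t)=\Big(\frac x{x+t^2}\Big)^2 .$$
Take the grid $t_l=(\eta/K)(1+\eta)^l$ for $0\le l\le r$, where $r=O(\epsilon^{-1}\log K)$ is the first index with $t_r\ge2/\eta$.

For $\sqrt x\in[1/K,2]$, the integral of $f_x$ over $[0,t_0]$ is at most $\eta\sqrt x$. The integral over $[t_r,\infty)$ is at most $x^2/(3t_r^3)\le\eta\sqrt x$. Since $f_x$ is decreasing,
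$$\int_{t_l}^{t_{l+1}}f_x\ \le\ \eta\,t_l\,f_x(t_l)\ \le\ (1+\eta)\int_{t_l/(1+\eta)}^{t_l}f_x .$$
Summing over $l$ gives $\frac{4\eta}\pi\sum_{l<r}t_lf_x(t_l)=(1\pm O(\eta))\sqrt x$. Applying this to the eigenvalues of $H$, we obtain
$$Q_{jj}=(1\pm O(\eta))\,\frac{4\eta}\pi\sum_{l<r}t_l\|R_le_j\|^2,\qquad R_l=I-t_l^2(H+t_l^2I)^{-1}.\tag{6.1}$$

**Part 2: The systems are cheap.** Fix $t=t_l$, and let $\Lambda_t=(\Lambda^2+t^2I)^{1/2}$ and $B=M\Lambda_t^{-1}$. Then
$$(H+t^2I)^{-1}=\Lambda_t^{-1}(I+B^\top B)^{-1}\Lambda_t^{-1},\qquad\|B\|_F\le K .$$

Partition the columns into the sets $J_h=\{j:2^h\le c_j<2^{h+1}\}$. On $J_h$ the diagonal entries of $\Lambda_t$ are at least $\epsilon2^h/N$. Since $\|M\|_*\le1$, we have $\|B_{J_h}\|_*\le N/(\epsilon2^h)$. Lemma 3.2 gives
$$\Psi(B)\le(1+\log_2N)\,N/\epsilon .$$

Theorem 3.1 therefore provides an operator $Y$ that is built and applied in time $N\epsilon^{-1}2^{O(\sqrt{\log K})}$. Define $\tilde R_l=I-t^2\Lambda_t^{-1}Y\Lambda_t^{-1}$. Because $\|t\Lambda_t^{-1}\|\le1$, we have $\|\tilde R_l-R_l\|\le K^{-c'}$, for any constant $c'$ that we choose.

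**Part 3: Estimating all coordinates.** We have $\|R_l\|\le1$, and the coefficients in (6.1) sum to $O(1/\eta)$. So replacing each $R_l$ by $\tilde R_l$ changes the sum by $O(K^{-c'}/\eta)$. Since $Q_{jj}\ge1/K$, this is at most $\eta Q_{jj}$ for a sufficiently large $c'$.

The operator $\tilde R_l$ is symmetric. Applying it to $O(\eta^{-2}\log K)$ Gaussian vectors thus estimates every $\|\tilde R_le_j\|^2$ within $1+\eta$, by Lemma 2.4. Substituting these estimates into (6.1) and multiplying by $1+O(\eta)$ gives $q_j\in[Q_{jj},(1+\epsilon)Q_{jj}]$.

There are $O(\epsilon^{-3}\log^2K)$ applications of the operators in total, which proves the time bound. A union bound over the $r$ grid points gives the success probability. ∎

## References

[ABG+20] S. Abbasi-Zadeh, N. Bansal, G. Guruganesh, A. Nikolov, R. Schwartz, M. Singh. Sticky Brownian rounding and its applications to constraint satisfaction problems. SODA 2020.

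[ALS21] R. Alweiss, Y. P. Liu, M. Sawhney. Discrepancy minimization via a self-balancing walk. STOC 2021.

[And79] T. Ando. Concavity of certain maps on positive definite matrices and applications to Hadamard products. *Linear Algebra and its Applications*, 1979.

[Ban10] N. Bansal. Constructive algorithms for discrepancy minimization. FOCS 2010.

[CCLY19] M. B. Cohen, B. Cousins, Y. T. Lee, X. Yang. A near-optimal algorithm for approximating the John ellipsoid. COLT 2019.

[CMM17] M. B. Cohen, C. Musco, C. Musco. Input sparsity time low-rank approximation via ridge leverage score sampling. SODA 2017.

[CNN11] M. Charikar, A. Newman, A. Nikolov. Tight hardness results for minimizing discrepancy. SODA 2011.

[DMR+22] S. Denisov, H. B. McMahan, K. Rush, A. Smith, A. Thakurta. Improved differential privacy for SGD via optimal private linear operators on adaptive streams. NeurIPS 2022.

[DMY25] M. Dereziński, C. Musco, J. Yang. Faster linear systems and matrix norm approximation via multi-level sketched preconditioning. SODA 2025.

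[DS25] M. Dereziński, A. Sidford. Approaching optimality for solving dense linear systems with low-rank structure. arXiv:2507.11724, 2025.

[DSW22] Y. Deng, Z. Song, O. Weinstein. Discrepancy minimization in input-sparsity time. arXiv:2210.12468, 2022.

[JR22] H. Jiang, V. Reis. A tighter relation between hereditary discrepancy and determinant lower bound. SOSA 2022.

[JSS23] V. Jain, A. Sah, M. Sawhney. Spencer's theorem in nearly input-sparsity time. SODA 2023.

[KLM+14] M. Kapralov, Y. T. Lee, C. Musco, C. Musco, A. Sidford. Single pass spectral sparsification in dynamic streams. FOCS 2014.

[Lar23] K. G. Larsen. Fast discrepancy minimization with hereditary guarantees. SODA 2023.

[LM12] S. Lovett, R. Meka. Constructive discrepancy minimization by walking on the edges. FOCS 2012.

[LN24] L. Li, A. Nikolov. On the gap between hereditary discrepancy and the determinant lower bound. *SIAM Journal on Discrete Mathematics*, 2024.

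[LSS08] T. Lee, A. Shraibman, R. Špalek. A direct product theorem for discrepancy. CCC 2008.

[LSV86] L. Lovász, J. Spencer, K. Vesztergombi. Discrepancy of set-systems and matrices. *European Journal of Combinatorics*, 1986.

[MNS+18] C. Musco, P. Netrapalli, A. Sidford, S. Ubaru, D. P. Woodruff. Spectrum approximation beyond fast matrix multiplication: algorithms and hardness. ITCS 2018.

[MNT20] J. Matoušek, A. Nikolov, K. Talwar. Factorization norms and hereditary discrepancy. *International Mathematics Research Notices*, 2020.

[Ope26] OpenAI. An upper bound of 9/4 for the matrix multiplication exponent. Preprint, 2026.

[SS11] D. A. Spielman, N. Srivastava. Graph sparsification by effective resistances. *SIAM Journal on Computing*, 2011.

[ST14] D. A. Spielman, S.-H. Teng. Nearly linear time algorithms for preconditioning and solving symmetric, diagonally dominant linear systems. *SIAM Journal on Matrix Analysis and Applications*, 2014.

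[Tro12] J. A. Tropp. User-friendly tail bounds for sums of random matrices. *Foundations of Computational Mathematics*, 2012.
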